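\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}

\def\E{{\rm E}}
\def\Cs{C_{\rm sum}}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\var}{var}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{coroll}{Corollary}
\newtheorem{example}{Example}
\def\qed{\hfill$\square$}

\title{A multimodal entropy bound and the sum capacity of the moderately weak Gaussian interference channel}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
When both cross links of the two-user Gaussian interference channel are weak, its sum capacity has been known only for interference low enough to be treated as noise. We determine it in a regime where the optimal scheme decodes part of the interference. There are two contributions. First, the entropy of a multimodal density is at most the entropy of its modes plus that of the mode label. We obtain a counterpart of this bound for the noisy sum of two \textit{arbitrary} independent random vectors, for which no modes are given. Second, we use it to find the global maximum, in every dimension, of an entropy contrast that controls the sum rate. For the symmetric real channel with cross gain $0<|g|\le1/7$ and signal-to-noise ratio $P\ge g^{-6}$, the sum capacity is exactly
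\[
\frac12\log\frac{(1+P+g^2P)(1+g^2)^2}{4g^2}.
\]
An exact formula is also proved for asymmetric channels. In both cases the Han--Kobayashi scheme with Gaussian codebooks and no time sharing is optimal.
\end{abstract}

\begin{keywords}
Gaussian interference channel. Sum capacity. Han--Kobayashi scheme. Entropy power. Multimodal densities.
\end{keywords}

\section{Introduction}

The two-user Gaussian interference channel is
\begin{equation}\label{e:channel}
Y_1=X_1+g_2X_2+Z_1,\qquad Y_2=X_2+g_1X_1+Z_2,
\end{equation}
where the noises are standard Gaussian and independent over time. Transmitter $i$ has average power $P_i$ and sends an independent message to receiver $i$. The sum capacity $\Cs$ is the supremum of $R_1+R_2$ over the achievable rate pairs. We consider the \emph{weak} channel, $0<|g_i|<1$, whose capacity has been an open problem since the 1970s.

Throughout the paper, $\{i,j\}=\{1,2\}$, logarithms are natural, and
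\[
\gamma_i=g_i^2,\qquad \eta_i=\gamma_iP_i,\qquad \Sigma_i=1+P_i+\eta_j .
\]
Thus $\eta_i$ is the interference-to-noise ratio caused by user $i$, and $\Sigma_i$ is the largest possible variance of $Y_i$.

We begin with the two standard coding approaches and what is known about their optimality. The results are then stated.

\subsection{Treating interference as noise and rate splitting}

\begin{itemize}
\item In the first approach, each receiver decodes only its own message and treats the other signal as noise.

\item In the second \cite{Carleial,HK}, each input is the sum of a \textit{common} codeword, decoded by both receivers, and a \textit{private} one, decoded by the intended receiver only. Its general form is the Han--Kobayashi scheme. The input is then a mixture: the common codeword selects a mode, and the private one gives the position within that mode.
\end{itemize}

\subsection{Related works}

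\begin{itemize}
\item \textit{Exact results}\\
The capacity region is known when both cross links are strong \cite{HK,Sato}. The sum capacity is known when one link is absent, or when one is strong and the other weak \cite{Sason,MK}. For two weak links, it was found in \cite{MK,SKC,AV} in the noisy interference regime, where the first approach is optimal. For a symmetric channel this regime is $|g|(1+g^2P)\le1/2$. The corner points of the region were settled in \cite{PW}. As far as we know, the sum capacity has not been established for any weak channel with finite powers outside the noisy interference regime.

\item \textit{Approximate results}\\
Etkin, Tse and Wang \cite{ETW} determined the capacity region to within half a bit per user and real dimension. In the \emph{moderately weak} regime $P^{2/3}<g^2P<P$, the gap between their bounds does not vanish at high power. Other outer bounds appear in \cite{Kramer,Etkin,Nam,GN}. The closest work to ours is that of Nam \cite{Nam}. By giving each receiver a noisy copy of the interfering signal, he characterized the symmetric capacity in this regime to within about $0.1$ bit, and obtained the limit $P\to\infty$ for $g^2=1/4$ and $g^2=1/2$.

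\item \textit{Optimality of Gaussian inputs}\\
The Han--Kobayashi scheme is suboptimal for some discrete channels \cite{NXY}. For the Gaussian channel, non-Gaussian perturbations improve some of the associated entropy functionals \cite{AZ,Liu}, so Gaussian optimality cannot be taken for granted. Optimality of Gaussian inputs was announced in the preprint \cite{Khandani}. We do not use it, and the later works \cite{GN,Liu} treat the question as open.

\item \textit{Entropy of multimodal mixtures}\\
In their study of blind source separation, Vrins, Pham and Verleysen \cite{VPV} analyzed the entropy of linear combinations of independent multimodal sources. They bounded it by the entropy of the modes plus the entropy of a discrete label, and showed that the bound is attained as the modes separate. We use this decomposition in Example~\ref{ex1} and to interpret Lemma~\ref{lemma1}.
\end{itemize}

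\subsection{Objectives and organization of the paper}

Two capacity results will be proved. The first covers the moderately weak regime of the symmetric channel for all cross gains up to $1/7$.

\begin{theorem}\label{th1}
Let $\gamma_1=\gamma_2=\gamma\le1/49$ and $P_1=P_2=P$. Then
\begin{equation}\label{e:main}
\Cs\le\frac12\log\frac{(1+P+\gamma P)(1+\gamma)^2}{4\gamma}.
\end{equation}
Equality holds whenever $P\ge(1-\gamma^3)/[\gamma^3(1+\gamma)]$, and in particular whenever $P\ge\gamma^{-3}$.
\end{theorem}

The second shows that symmetry is not needed. For $\theta\in(0,1)$, put $\theta_1=\theta$, $\theta_2=1-\theta$ and
\begin{equation}\label{e:Phi}
\Phi_i=1+(1-\gamma_1)(1-\gamma_2)\,\theta_i^2/\gamma_i .
\end{equation}

\begin{theorem}\label{th2}
For every $L\ge1$ there exist $\gamma_0,C_0>0$ with the following property. Suppose that
\[
\gamma_1,\gamma_2\le\gamma_0,\qquad 1/L\le\eta_1/\eta_2\le L,\qquad \eta_1,\eta_2\ge C_0/(\gamma_1\gamma_2).
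\]
Then the equation $\Sigma_1\Phi_2=\Sigma_2\Phi_1$ has a unique solution $\theta\in(0,1)$, and for this solution
\[
\Cs=\tfrac12\log(\Sigma_1\Phi_2).
\]
\end{theorem}

The achievability parts are classical. The contribution is the converse.

Section~\ref{s:contrast} reduces the converse to the maximization of an entropy contrast, and exhibits a large family of multimodal inputs on which this contrast is flat. Section~\ref{s:bound} gives an entropy bound that is asymptotically tight on that family. Section~\ref{s:max} deduces the global maximum and the two theorems. Section~\ref{s:obs} discusses their scope. The lemmas are proved in the Appendix.

\section{An entropy contrast for the sum rate}\label{s:contrast}

\subsection{Theoretic development}

All random vectors take values in $\mathbb R^n$ and have finite second moments. We write $H$ for differential entropy and $h$ for discrete entropy. The letter $Z$ denotes a standard Gaussian vector, independent of the inputs. The entropy power and the Fisher information per coordinate of a vector with density $p$ are
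\[
N(X)=\frac{e^{2H(X)/n}}{2\pi e},\qquad J(X)=\frac1n\E\|\nabla\log p(X)\|^2 .
\]
For any vector $X$ and $t>0$, put $N_X(t)=N(X+\sqrt tZ)$ and $J_X(t)=J(X+\sqrt tZ)$. We use three classical facts (see also \cite{DCT}).
\begin{itemize}
\item \textit{De Bruijn's identity} \cite{Stam}: $N_X'(t)=N_X(t)J_X(t)$.
\item \textit{Costa's theorem} \cite{Costa}: $N_X$ is concave on $(0,\infty)$.
\item \textit{Stam's inequality} \cite{Stam}: $N(X)J(X)\ge1$ when $X$ has a smooth density and finite Fisher information.
\end{itemize}

Fix $\lambda_1,\lambda_2>0$ with $\lambda_1+\lambda_2=1$. For independent vectors $X_1,X_2$, with $Y_1,Y_2$ as in (\ref{e:channel}), define the \emph{contrast}
\begin{equation}\label{e:contrast}
F(X_1,X_2)=\lambda_1\log N(Y_1)+\lambda_2\log N(Y_2)-\log N(g_1X_1+Z)-\log N(g_2X_2+Z).
\end{equation}
Consider a sequence of codes with vanishing error probability, and let $X_1,X_2$ be the codewords. Fano's inequality gives
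\[
R_i\le\frac1nI(X_i;Y_i)+o(1)=\frac12\log\frac{N(Y_i)}{N(g_jX_j+Z)}+o(1).
\]
The power constraints give $N(Y_i)\le\Sigma_i$. Adding the two rates, we obtain
\begin{equation}\label{e:fano}
\Cs\le\tfrac12\big[\lambda_2\log\Sigma_1+\lambda_1\log\Sigma_2+\sup F\big].
\end{equation}
The supremum is over all dimensions and all independent inputs, with no power constraint.

Suppose that the $X_i$ are white Gaussian and that $g_iX_i$ has variance $y_i$ per coordinate. Then $F$ equals
\[
\Gamma(y_1,y_2)=\sum_{i=1}^2\big[\lambda_i\log(y_i/\gamma_i+1+y_j)-\log(1+y_i)\big].
\]
We parametrize the weights and a stationary point $(x_1,x_2)$ of $\Gamma$ together, by $\theta\in(0,1)$:
\begin{equation}\label{e:param}
s_i=\frac1{\theta_j+\gamma_j\theta_i},\quad x_i=s_i-1,\quad K_i=\frac{x_i}{\gamma_i},\quad Q_i=K_i+s_j,\quad \lambda_i=\theta_j\gamma_iQ_i .
\end{equation}
All these numbers are positive. Since $\theta_j\gamma_is_j=1-\theta_is_j$, we have $\lambda_i=\theta_jx_i+1-\theta_is_j$, whence $\lambda_1+\lambda_2=1$. Moreover,
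\begin{equation}\label{e:stat}
\frac{\partial\Gamma}{\partial y_i}(x_1,x_2)=\frac{\lambda_i}{\gamma_iQ_i}+\frac{\lambda_j}{Q_j}-\frac1{s_i}=\theta_j+\gamma_j\theta_i-\frac1{s_i}=0 .
\end{equation}
With $u_i=x_i/s_i=(1-\gamma_j)\theta_i$, one finds
\[
\frac{Q_i}{s_1s_2}=1+\frac{u_i(1-\gamma_i-u_j)}{\gamma_i}=\Phi_i .
\]
The stationary value is therefore
\begin{equation}\label{e:Fstar}
F^*=\Gamma(x_1,x_2)=\lambda_1\log\Phi_1+\lambda_2\log\Phi_2 .
\end{equation}
Our aim is to show that $\sup F=F^*$.

\subsection{Multimodal inputs}

The Gaussian pair is far from being the only candidate. Let $p=\sum_m\pi_mp_m$ be a finite mixture of scalar Gaussian densities with a common variance $\sigma^2$. By \cite[Lemma 1 and Corollary 1]{VPV},
\begin{equation}\label{e:VPV}
H(p)\le h(\pi)+\tfrac12\log(2\pi e\sigma^2),
\end{equation}
and the difference tends to zero as the smallest distance between the means, divided by $\sigma$, tends to infinity.

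\begin{example}\label{ex1}
Take $n=1$ and $X_i=\ell U_i+\sqrt{K_i}\,G_i$. The labels $U_i$ take finitely many values, the $G_i$ are standard Gaussian, and the four variables are independent. Each of the four densities in (\ref{e:contrast}) is a mixture of the above kind, so that
\[
\lim_{\ell\to\infty}F(X_1,X_2)=F^*-2\sum_{i=1}^2\lambda_i\big[h(U_1)+h(U_2)-h(U_i+g_jU_j)\big].
\]
The brackets are nonnegative. They vanish unless two modes collide at a receiver. Hence the value $F^*$ is approached by inputs with arbitrary label entropies.
\end{example}

These inputs imitate rate splitting, with $U_i$ as the common codeword. A proof of $F\le F^*$ must be asymptotically tight for all of them at once. In particular, it cannot lose anything on inputs that are very far from Gaussian.

\section{Entropy bound for a noisy sum}\label{s:bound}

We look for an upper bound on $N(A+V+Z)$, where $A$ is the useful signal and $V$ the interference. It should involve only the functions $N_A$ and $N_V$. We first interpret its form on multimodal inputs, and then state it for arbitrary inputs.

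\subsection{Informal interpretation}

Let $A$ and $V$ have well separated Gaussian modes, with variances $K$ and $x$ and labels $U_A$ and $U_V$. In dimension one, (\ref{e:VPV}) suggests
\begin{equation}\label{e:informal}
N_A(t)\approx e^{2h(U_A)}(K+t),\qquad N_V(t)\approx e^{2h(U_V)}(x+t),
\end{equation}
and it gives
\begin{equation}\label{e:target}
N(A+V+Z)\le e^{2h(U_A)+2h(U_V)}(K+x+1).
\end{equation}
The last bound comes from revealing the labels. An arbitrary code has no labels, so a substitute is needed.

Put $T=V+W$, where $W$ is Gaussian with $\cov(W,Z)=-x$. If the modes of $V$ are far apart, $T$ reveals $U_V$. Within a mode, $T$ is uncorrelated with $V+Z$, hence independent of it. So $T$ plays the role of the label, and it is defined for every $V$.

Revealing $T$ leads to the joint entropy of $A$ and $V$ observed in correlated Gaussian noises. This entropy can be bounded through Fisher information. Done directly, that bound would involve $J_A(t)$ for some $t<1$. Such a quantity is useless here, because it is large for a good private codebook. We therefore first add noise to the observation of $A$, and compensate in $T$ so that nothing is lost within a mode. Only $J_A(t)$ for a large $t$ is then required.

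\subsection{Upper bound for arbitrary inputs}

\begin{lemma}\label{lemma1}
Let $K,x>0$, $s=1+x$ and $\max(s^2,2s)<v<\tau$. Define
\[
k=\frac{v-s}{K+v},\qquad \beta=v-2s+k^2(\tau-v),\qquad a=\frac{k^2(K+\tau)^2}{\beta},
\]
and assume that $a<\tau$. Then, for all independent vectors $A$ and $V$,
\begin{equation}\label{e:bound}
N(A+V+Z)\le\frac{N_A(v)\,N_A(\tau-a)}{v\,N_A(\tau)}\cdot\frac{N_V(1)^2}{N_V(1-s^2/v)}\cdot\big[1+aJ_A(\tau-a)+\beta J_V(1)\big].
\end{equation}
Equality holds if $A$ and $V$ are white Gaussian with variances $K$ and $x$.
\end{lemma}

The proof is in the Appendix.

The right hand side of (\ref{e:bound}) is homogeneous of degree one in each of the functions $N_A$ and $N_V$. Substituting (\ref{e:informal}) therefore returns exactly the right hand side of (\ref{e:target}). In this sense Lemma~\ref{lemma1} extends the multimodal bound to inputs whose modes are unknown or do not exist.

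Two of its three steps use known ideas. Side information whose noise is correlated with the channel noise was used in \cite{MK,SKC,AV}, and a noisy copy of the interference in \cite{Etkin,Nam}. The Fisher information step is a version, for a pair of observations, of Courtade's reverse inequality $N(X+Y)\le N(X)N(Y)[J(X)+J(Y)]$ \cite{Courtade}. We have not seen the intermediate step, which raises the noise level of $A$ at no cost.

\section{Global maximum of the contrast and sum capacity}\label{s:max}

Applying Lemma~\ref{lemma1} at both receivers splits the contrast into two terms, one for each user. By Costa's theorem, each term is a functional of a concave function. We study this functional first.

\subsection{The functional of one user}

Let $0<t_0\le t_*\le t_1<1$, $\alpha=1-t_1$, and $\lambda,\lambda',c,c'>0$. For a positive, concave and differentiable function $f$ on $(0,\infty)$, define
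\begin{equation}\label{e:functional}
{\cal E}(f)=\lambda\Big[\log\frac{f(t_0)f(t_1)}{f(1)^2}+c\,\frac{f'(t_1)}{f(t_1)}\Big]+\lambda'\Big[\log\frac{f(1)}{f(t_*)}+c'\,\frac{f'(1)}{f(1)}\Big].
\end{equation}
This is unchanged when $f$ is multiplied by a constant, which reflects the cancellation of the label entropies in Example~\ref{ex1}. For $p\in[0,1/t_1]$, let $e(p)$ be the value of $\cal E$ at the affine function $t\mapsto1+p(t-t_1)$.

\begin{lemma}\label{lemma2}
Assume that
\[
\lambda(t_1-t_0)\ge\lambda'(t_1-t_*),\qquad (2\lambda-\lambda')\frac{\alpha}{1-\alpha}\le\lambda'c' .
\]
Then $e$ is concave on $[0,1/t_1]$. For every $f$ as above, $p=f'(t_1)/f(t_1)$ lies in this interval and ${\cal E}(f)\le e(p)$.
\end{lemma}

\subsection{Global maximum of $F$}

Fix $\theta$ and the quantities (\ref{e:param}). Given two numbers $v_1,v_2$, put
\[
k_i=\frac{v_i-s_j}{K_i+v_i},\qquad \beta_i=v_i-2s_j+k_i^2\Big(\frac1{\gamma_i}-v_i\Big),\qquad \alpha_i=\frac{k_i^2s_i^2}{\gamma_i\beta_i},\qquad B_i=\frac{s_i}{s_i-\alpha_i}+\frac{\beta_i}{s_j}.
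\]
We call $\theta$ \emph{admissible} if $v_1,v_2$ can be chosen so that, for $i=1,2$,
\begin{align}
&\max(s_j^2,2s_j)<v_i<1/\gamma_i,\tag{a}\\
&\gamma_iv_i\le1-s_i^2/v_j\le1-\alpha_i,\tag{b}\\
&\lambda_i(1-\alpha_i-\gamma_iv_i)\ge\lambda_j(s_i^2/v_j-\alpha_i),\tag{c}\\
&(2\lambda_i-\lambda_j)\,\alpha_i/(1-\alpha_i)\le\lambda_j\beta_j/B_j.\tag{d}
\end{align}

\begin{lemma}\label{lemma3}
If $\theta$ is admissible, then $F(X_1,X_2)\le F^*$ for all independent vectors $X_1,X_2$, in every dimension.
\end{lemma}

The four conditions are explicit inequalities in $\gamma_1,\gamma_2,\theta,v_1,v_2$. They hold in the cases we need.

\begin{lemma}\label{lemma4}
(i) If $\gamma_1=\gamma_2\le1/49$, then $\theta=1/2$ is admissible.

(ii) For every $\varepsilon\in(0,1/2)$ there exists $\gamma_0>0$ such that every $\theta\in[\varepsilon,1-\varepsilon]$ is admissible when $\gamma_1,\gamma_2\le\gamma_0$.
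\end{lemma}

When $\gamma_1=\gamma_2=\gamma$ and $\theta=1/2$, formulas (\ref{e:Phi}) and (\ref{e:param}) reduce to
\begin{equation}\label{e:sym}
\lambda_i=\frac12,\quad s_i=\frac2{1+\gamma},\quad K_i=\frac{1-\gamma}{\gamma(1+\gamma)},\quad Q_i=\frac1\gamma,\quad \Phi_i=\frac{(1+\gamma)^2}{4\gamma}.
\end{equation}
This gives the following sharp entropy inequality.

\begin{coroll}\label{coroll}
If $0<|g|\le1/7$ and $X_1,X_2$ are independent, then
\[
\sqrt{N(X_1+gX_2+Z)\,N(X_2+gX_1+Z)}\le\frac{(1+g^2)^2}{4g^2}\,N(gX_1+Z)\,N(gX_2+Z).
\]
Equality holds for white Gaussian inputs of variance $(1-g^2)/[g^2(1+g^2)]$.
\end{coroll}

\subsection{Sum capacity}

Combining (\ref{e:fano}), (\ref{e:Fstar}) and Lemma~\ref{lemma3}, we get for every admissible $\theta$ and all powers
\begin{equation}\label{e:outer}
\Cs\le\frac{\lambda_1}2\log(\Sigma_2\Phi_1)+\frac{\lambda_2}2\log(\Sigma_1\Phi_2).
\end{equation}
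The matching lower bound is the standard rate splitting scheme \cite{Carleial,HK}, with private powers $K_1$ and $K_2$.

\begin{lemma}\label{lemma5}
Suppose that $\Sigma_1\Phi_2=\Sigma_2\Phi_1$, that $P_i\ge K_i$ for $i=1,2$, and that
\begin{equation}\label{e:feasible}
(Q_1+\eta_2-x_2)(Q_2+\eta_1-x_1)\ge\Sigma_1Q_2 .
\end{equation}
Then the sum rate $\frac12\log(\Sigma_1\Phi_2)$ is achievable with Gaussian codebooks and no time sharing.
\end{lemma}

\medskip
\noindent{\bf Proof of Theorem~\ref{th1}.}
Take $\theta=1/2$. By Lemma~\ref{lemma4} and (\ref{e:sym}), inequality (\ref{e:outer}) is (\ref{e:main}).

Put $w=P-K_1$, so that $\Sigma_1=1/\gamma+(1+\gamma)w$. For $w>0$, condition (\ref{e:feasible}) reads
\[
(1/\gamma+\gamma w)^2\ge[1/\gamma+(1+\gamma)w]/\gamma ,
\]
which is equivalent to $w\ge(1-\gamma)/\gamma^3$. Since $K_1+(1-\gamma)/\gamma^3=(1-\gamma^3)/[\gamma^3(1+\gamma)]$, Lemma~\ref{lemma5} gives equality in the stated range. \qed

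\medskip
\noindent{\bf Proof of Theorem~\ref{th2}.}
Let $\varepsilon=1/(3\sqrt L)$ and $C_0=4/\varepsilon$. Take $\gamma_0\le1/(2L)$ small enough for Lemma~\ref{lemma4}(ii). Since $\eta_i\ge1$, the number $\gamma_i\Sigma_i=\eta_i+\gamma_i(1+\eta_j)$ lies in $[\eta_i,2\eta_i]$.

With $\kappa=(1-\gamma_1)(1-\gamma_2)$, the equation $\Sigma_1\Phi_2=\Sigma_2\Phi_1$ is
\[
\frac{\gamma_1+\kappa\theta^2}{\gamma_2+\kappa(1-\theta)^2}=\frac{\gamma_1\Sigma_1}{\gamma_2\Sigma_2}.
\]
The right hand side lies in $[1/(2L),2L]$. The left hand side is strictly increasing in $\theta$. As $\gamma_1,\gamma_2\to0$, its limit is at most $1/(4L)$ at $\theta=\varepsilon$ and at least $4L$ at $\theta=1-\varepsilon$. After decreasing $\gamma_0$ if necessary, there is thus a unique solution, and it lies in $[\varepsilon,1-\varepsilon]$. This solution is admissible, so (\ref{e:outer}) gives $\Cs\le\frac12\log(\Sigma_1\Phi_2)$.

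For the reverse inequality, note that $x_i<s_i\le1/\varepsilon$. Hence $\eta_i\ge x_i$, that is $P_i\ge K_i$, and $Q_2\le2/(\varepsilon\gamma_2)$. Therefore
\[
\Sigma_1Q_2\le\frac{4\eta_1}{\varepsilon\gamma_1\gamma_2}\le\eta_1\eta_2 .
\]
As $Q_i\ge x_j$, this implies (\ref{e:feasible}), and Lemma~\ref{lemma5} applies. \qed

\begin{example}\label{ex2}
For $g=0.1$ and $P=10^6$, the sum capacity is $12.309$ bits per channel use, to three decimals. The bound obtained by removing one cross link, which is the one used in \cite{ETW} for this regime, is $13.295$ bits. In the optimal scheme, each private signal reaches the other receiver with power $(1-g^2)/(1+g^2)$, just below the noise level.
\end{example}

\section{Complementary observations}\label{s:obs}

\subsection{Impact of the last two steps of Lemma~\ref{lemma1}}

The side variable $T$ alone does not give an exact result. Inequality (\ref{e:step1}) of the Appendix holds for any jointly Gaussian $W$ with a nonsingular noise covariance. For the symmetric channel, take $\var W=1$ and $v=\var(Z-W)=4/(1+4\gamma)$, so that $\var(W|Z-W)=\gamma v$. Bound the joint entropy in (\ref{e:step1}) by the sum of the marginal entropies. With $\lambda_1=\lambda_2=1/2$, all input-dependent terms cancel between the two receivers, leaving
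\[
F\le\log\frac{1+4\gamma}{4\gamma}.
\]
This is a bound of the type found in \cite{Nam}. It gives $12.323$ bits in Example~\ref{ex2}, and it exceeds $F^*$ for every $\gamma\in(0,1)$. The other two steps, together with Costa's theorem, remove the remaining gap.

\subsection{Note on the range of the results}

Some restriction on the gain is necessary in Corollary~\ref{coroll}. Take $X_2=0$ and let $X_1$ be Gaussian with variance tending to infinity. The contrast then tends to $\log(1/|g|)$, which exceeds $F^*$ when $4|g|>(1+g^2)^2$. This is the case for $0.3\le|g|<1$. We do not know whether the corollary holds up to the crossing point $|g|\approx0.296$.

The power threshold in Theorem~\ref{th1} comes from achievability only. Above it, the proof of Lemma~\ref{lemma5} allows an interval of common rate pairs. A whole segment of the boundary of the capacity region is thus determined.

Finally, $N_{gX}$ depends on $g$ only through $|g|$, even when $g$ acts on $\mathbb C^n=\mathbb R^{2n}$. Both theorems therefore hold for the complex channel with arbitrary phases, with $\gamma_i=|g_i|^2$ and without the factor $1/2$.

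\section{Conclusion}

The sum capacity of the two-user Gaussian interference channel has been determined in the moderately weak regime for small cross gains, and Gaussian rate splitting has been shown to attain it. The relevant entropy contrast is flat along multimodal inputs. In the converse, a Gaussian side variable takes the place of the mode label, and yields a bound that is valid for every code and tight on these inputs.

The full capacity region remains open. So does the sum capacity for larger weak gains, and for powers between the noisy interference regime and the threshold of Theorem~\ref{th1}.

\appendices
\section{Proofs of Lemmas}

\noindent{\bf Proof of Lemma~\ref{lemma1}.}
All Gaussian noises below are centered, have i.i.d. coordinates (jointly), and are independent of $(A,V)$. Variances and covariances are per coordinate. Every entropy that appears is finite, because the vectors have finite second moments and the noise covariances are nonsingular.

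\emph{Step 1: revealing $T$.} Let $W$ be jointly Gaussian with $Z$, with
\[
\var W=v-1-2x,\qquad \cov(W,Z)=-x .
\]
This is possible because $v>s^2$ means $\var W>x^2$. Put $S=V+Z$, $T=V+W$ and $D=S-T=Z-W$. Then
\[
\var D=v,\qquad \cov(D,Z)=s,\qquad \cov(D,W)=-(v-s),
\]
and $\var(W|D)=\var(Z|D)=1-s^2/v$. Since $A$ is independent of $(S,T)$,
\[
H(A+S)-H(S)=I(A;A+S)\le I(A;A+S\,|\,T)=H(A+D\,|\,T)-H(D\,|\,T).
\]
Adding and subtracting $H(T)$ gives
\begin{equation}\label{e:step1}
H(A+S)\le H(S)+H(A+D,T)-H(D)-H\big(V+\sqrt{\var(W|D)}\,Z\big).
\end{equation}

\emph{Step 2: raising the noise level of $A$.} Let $D'$ be a Gaussian noise of variance $\tau-v$, independent of everything else. Put
\[
M=A+D+D',\qquad M'=T-kD' .
\]
Then
\[
H(T\,|\,A+D)=H(T\,|\,A+D,D')=H(M'\,|\,M,D')\le H(M'\,|\,M).
\]
Consequently
\begin{equation}\label{e:step2}
H(A+D,T)\le H(A+D)-H(M)+H(M,M').
\end{equation}

\emph{Step 3: bounding the joint entropy.} The noises $D+D'$ in $M$ and $W-kD'$ in $M'$ have variances $\tau$ and $1+\beta$. Their covariance is
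\[
-(v-s)-k(\tau-v)=-k(K+\tau)=-\sqrt{a\beta}.
\]
Hence $(M,M')$ has the law of $(\tilde A+\sqrt a\,G,\ \tilde V-\sqrt\beta\,G)$, where
\[
\tilde A=A+\sqrt{\tau-a}\,G',\qquad \tilde V=V+G'',
\]
and $G,G',G''$ are independent standard Gaussian vectors. With this representation,
\[
H(M,M')=H(\tilde A)+H(\tilde V)+H(G)-H(G\,|\,M,M').
\]
The conditional density of $G$ at $\xi$, given $(M,M')=(m,m')$, is proportional to
\[
e^{-\|\xi\|^2/2}\,p_{\tilde A}(m-\sqrt a\,\xi)\,p_{\tilde V}(m'+\sqrt\beta\,\xi).
\]
It is smooth and positive, with Gaussian decay. Its logarithmic gradient, evaluated at $G$, is
\[
-G-\sqrt a\,\nabla\log p_{\tilde A}(\tilde A)+\sqrt\beta\,\nabla\log p_{\tilde V}(\tilde V).
\]
The three terms are independent and centered. The Fisher information per coordinate of the conditional density therefore has mean
\[
\Lambda=1+aJ_A(\tau-a)+\beta J_V(1).
\]
Apply Stam's inequality to the conditional density, and then Jensen's inequality to the logarithm. This gives $H(G|M,M')\ge H(G)-\frac n2\log\Lambda$, whence
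\begin{equation}\label{e:step3}
H(M,M')\le H(\tilde A)+H(\tilde V)+\frac n2\log\Lambda .
\end{equation}

Insert (\ref{e:step3}) in (\ref{e:step2}), and the result in (\ref{e:step1}). We have
\[
N(S)=N(\tilde V)=N_V(1),\quad N(D)=v,\quad N(A+D)=N_A(v),\quad N(M)=N_A(\tau),\quad N(\tilde A)=N_A(\tau-a).
\]
Taking exponentials yields (\ref{e:bound}).

\emph{Equality.} Let $A$ and $V$ be white Gaussian with variances $K$ and $x$. Then $\cov(S,T)=0$, so $T$ is independent of $(A,S)$ and Step~1 is an equality. By the choice of $k$, the vector $M'+kM=T+k(A+D)$ is uncorrelated with $A+D$. It is also uncorrelated with $D'$. It is thus independent of $(M,D')$, and Step~2 is an equality. In Step~3 the conditional density is white Gaussian with a constant variance, so Stam's and Jensen's inequalities are equalities. \qed

\medskip
\noindent{\bf Proof of Lemma~\ref{lemma2}.}
A positive concave function on $(0,\infty)$ satisfies $0\le tf'(t)\le f(t)$. Hence $p\in[0,1/t_1]$. Normalize $f(t_1)=1$, and put
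\[
q=f'(1)/f(1),\qquad \omega=2\lambda-\lambda',\qquad d_0=t_1-t_0,\qquad d_*=t_1-t_* .
\]
Then
\begin{equation}\label{e:split}
{\cal E}(f)=\big[\lambda\log f(t_0)-\lambda'\log f(t_*)\big]+\lambda cp+\big[-\omega\log f(1)+\lambda'c'q\big].
\end{equation}

Consider the first bracket. Write $f(t_*)=1-d_*\mu$, with $\mu=p$ if $d_*=0$. Concavity gives $\mu\ge p$ and $0<f(t_0)\le1-d_0\mu$. The bracket is thus at most
\[
\chi(\mu)=\lambda\log(1-d_0\mu)-\lambda'\log(1-d_*\mu).
\]
Since $0\le d_*\le d_0$ and $\lambda'd_*\le\lambda d_0$, we have, for $r=1,2$ and $0\le\mu<1/d_0$,
\[
\lambda'\Big(\frac{d_*}{1-d_*\mu}\Big)^r\le\lambda\Big(\frac{d_0}{1-d_0\mu}\Big)^r .
\]
So $\chi$ is nonincreasing and concave on $[0,1/d_0)$, and the first bracket is at most $\chi(p)$.

Consider the last bracket. The tangents to $f$ at $t_1$ and at $1$ give
\[
\frac1{1-\alpha q}\le f(1)\le1+\alpha p .
\]
It follows that $0\le q\le\bar q=p/(1+\alpha p)\le1$. Put $\zeta(q)=\omega\log(1-\alpha q)+\lambda'c'q$, so that
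\[
\zeta(\bar q)=-\omega\log(1+\alpha p)+\lambda'c'\bar q .
\]
If $\omega\le0$, the upper bounds on $f(1)$ and $q$ show that the bracket is at most $\zeta(\bar q)$. Both terms of $\zeta(\bar q)$ are then concave in $p$.

If $\omega>0$, the lower bound on $f(1)$ shows that the bracket is at most $\zeta(q)$. The function $\zeta$ is concave, and by the second hypothesis it is nondecreasing on $[0,1]$. The bracket is therefore again at most $\zeta(\bar q)$. This is concave in $p$, because $\bar q$ is.

In both cases ${\cal E}(f)\le\chi(p)+\lambda cp+\zeta(\bar q)$. The right hand side is concave in $p$, and by (\ref{e:split}) it equals $e(p)$. \qed

\medskip
\noindent{\bf Proof of Lemma~\ref{lemma3}.}
Write $N_i$ and $J_i$ for $N_{g_iX_i}$ and $J_{g_iX_i}$. By scaling,
\[
N_{X_i}(t)=N_i(\gamma_it)/\gamma_i,\qquad J_{X_i}(t)=\gamma_iJ_i(\gamma_it).
\]
Apply Lemma~\ref{lemma1} with $A=X_i$, $V=g_jX_j$, $K=K_i$, $x=x_j$, $v=v_i$ and $\tau=1/\gamma_i$. Since $K+\tau=s_i/\gamma_i$, we have $k=k_i$, $\beta=\beta_i$ and $a=\alpha_i/\gamma_i$. The hypotheses hold by (a) and (b), the latter giving $\alpha_i<1$. We obtain
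\begin{equation}\label{e:Yi}
N(Y_i)\le\frac{N_i(\gamma_iv_i)\,N_i(1-\alpha_i)}{\gamma_iv_i\,N_i(1)}\cdot\frac{N_j(1)^2}{N_j(1-s_j^2/v_i)}\cdot\Lambda_i,
\end{equation}
where $\Lambda_i=1+\alpha_iJ_i(1-\alpha_i)+\beta_iJ_j(1)$.

For white Gaussian inputs of variances $K_1,K_2$, inequality (\ref{e:Yi}) is an equality and $\Lambda_i=B_i$. For all inputs,
\[
\log\Lambda_i\le\log B_i+\Lambda_i/B_i-1 .
\]
Insert these bounds in (\ref{e:contrast}), and use $\lambda_1+\lambda_2=1$ and de Bruijn's identity. The result is
\[
F(X_1,X_2)\le b+{\cal E}_1(N_1)+{\cal E}_2(N_2),
\]
with equality for the Gaussian inputs just mentioned. Here $b$ is a constant independent of the inputs and of $n$, and ${\cal E}_i$ is the functional (\ref{e:functional}) with
\[
t_0=\gamma_iv_i,\quad t_*=1-\frac{s_i^2}{v_j},\quad t_1=1-\alpha_i,\quad \lambda=\lambda_i,\quad \lambda'=\lambda_j,\quad c=\frac{\alpha_i}{B_i},\quad c'=\frac{\beta_j}{B_j}.
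\]
Conditions (b), (c) and (d) are exactly the requirements of Lemma~\ref{lemma2}, and $N_i$ is concave by Costa's theorem. Hence
\begin{equation}\label{e:Fe}
F(X_1,X_2)\le b+e_1\big(J_1(1-\alpha_1)\big)+e_2\big(J_2(1-\alpha_2)\big),
\end{equation}
where $e_1$ and $e_2$ are smooth and concave.

It remains to locate their maxima. Apply (\ref{e:Fe}) to white Gaussian inputs, for which $N_i(t)=y_i+t$ is affine. We get, for all $y_1,y_2>0$,
\[
\Gamma(y_1,y_2)\le b+\sum_{i=1}^2e_i\Big(\frac1{y_i+1-\alpha_i}\Big),
\]
with equality at $(x_1,x_2)$. The two sides therefore have the same gradient at this point, and it vanishes by (\ref{e:stat}). So $e_i'(p_i^*)=0$ at $p_i^*=1/(x_i+1-\alpha_i)$. By concavity, $p_i^*$ is a global maximum point of $e_i$. The right hand side of (\ref{e:Fe}) is thus at most
\[
b+e_1(p_1^*)+e_2(p_2^*)=\Gamma(x_1,x_2)=F^* .
\]
\qed

\medskip
\noindent{\bf Proof of Lemma~\ref{lemma4}.}
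(i) We drop the indices and use (\ref{e:sym}). For $\gamma\le1/49$ we have $1.96\le s<2$ and $3s\gamma\le0.12$. Choose $v=3s$, so that (a) holds. Direct substitution gives
\[
k=\frac{4\gamma}{1+5\gamma},\qquad \beta=s(1+\delta),\qquad \delta=\frac{k^2(1-3s\gamma)}{s\gamma}=\frac{8\gamma(1-5\gamma)}{(1+5\gamma)^2},
\]
\[
\alpha=\frac{k^2s}{\gamma(1+\delta)}=\frac{32\gamma}{(1+\gamma)(1+18\gamma-15\gamma^2)} .
\]
Thus $32/\alpha=1/\gamma+19+3\gamma(1-5\gamma)\ge68$, that is, $\alpha\le8/17$. Now
\[
\gamma v\le0.12,\qquad 1/3\le1-s^2/v=1-s/3\le0.35,\qquad 1-\alpha\ge9/17 .
\]
This proves (b). Since $\lambda_1=\lambda_2$, condition (c) follows from (b).

Condition (d) reads $B/\beta\le(1-\alpha)/\alpha$, and the right hand side is at least $9/8$. We have
\[
\delta=\alpha(1+\delta)(1-3s\gamma)/s^2\ge0.22\,\alpha .
\]
The function $(1.96-\alpha)(1+0.22\,\alpha)$ is decreasing for $\alpha\ge0$, and it exceeds $1.64$ at $\alpha=8/17$. Therefore
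\[
\frac B\beta=\frac1{(s-\alpha)(1+\delta)}+\frac1s\le\frac1{1.64}+\frac1{1.96}<1.12<\frac98 .
\]

(ii) Choose $v_1=v_2=v=3/\varepsilon^2$. We always have $1<s_i\le1/\varepsilon$. Let $\gamma_1,\gamma_2\to0$. Uniformly for $\theta\in[\varepsilon,1-\varepsilon]$,
\[
s_i\to1/\theta_j,\qquad x_i\to\theta_i/\theta_j,\qquad \lambda_i=\theta_j(x_i+\gamma_is_j)\to\theta_i,\qquad k_i=O(\gamma_i).
\]
Hence $\beta_i\to v-2/\theta_j\ge1/\varepsilon^2$ and $\alpha_i=O(\gamma_i)$, while $B_i$ stays bounded.

Conditions (a) and (b) hold for small gains, because $\varepsilon^2/3\le s_i^2/v\le1/3$. In (c), the left hand side tends to $\theta_i\ge\varepsilon$, and the right hand side tends to $1/(\theta_jv)\le\varepsilon/3$. In (d), the left hand side tends to zero, and the right hand side is bounded below by a positive constant. \qed

\medskip
\noindent{\bf Proof of Lemma~\ref{lemma5}.}
User $i$ adds a common codeword of power $P_i-K_i$ and a private codeword of power $K_i$, both drawn from independent Gaussian codebooks. Receiver $i$ first decodes the two common codewords, treating the private ones as noise. It sees a Gaussian multiple access channel with noise variance $Q_i$ and received powers $(\eta_i-x_i)/\gamma_i$ and $\eta_j-x_j$.

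We have $\gamma_iQ_i=x_i+\gamma_is_j\le Q_j$. The individual constraint on the common rate $r_i$ is therefore tighter at receiver $j$ than at receiver $i$. Also $\Sigma_1/Q_1=\Sigma_2/Q_2$, because $Q_i=s_1s_2\Phi_i$. The sum constraints at the two receivers thus coincide. Both receivers succeed if
\[
r_i<\frac12\log\frac{Q_j+\eta_i-x_i}{Q_j}\quad(i=1,2),\qquad r_1+r_2<\frac12\log\frac{\Sigma_1}{Q_1}.
\]
By (\ref{e:feasible}), the two individual bounds add up to at least the last one. Hence $r_1+r_2$ can approach $\frac12\log(\Sigma_1/Q_1)$.

Receiver $i$ then subtracts the common codewords and decodes its private codeword against noise of variance $s_j$. This allows any private rate below $\frac12\log(Q_i/s_j)$. The total rate approaches
\[
\frac12\log\Big(\frac{\Sigma_1}{Q_1}\cdot\frac{Q_1}{s_2}\cdot\frac{Q_2}{s_1}\Big)=\frac12\log(\Sigma_1\Phi_2).
\]
\qed

\end{document}
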